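# Stability and instability of a uniform magnetic field in three-dimensional compressible MHD without resistivity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study viscous, non-resistive, compressible magnetohydrodynamics in $\mathbb R^3$ near a uniform magnetic field. Small perturbations that are summable along the field generate global classical solutions, with no symmetry or structural hypothesis. These solutions decay at the optimal rate $t^{-1/4}$, and their flow maps stay close to the identity. The last conclusion fails if summability is weakened to $p$-summability for any $p>1$. Moreover, in contrast with two dimensions, the equilibrium is nonlinearly unstable in every $H^s$. For Baire-generic Sobolev data, the solution either breaks down or has unbounded electric current in $L^2$.

## 1. Introduction

We consider on $\mathbb R^3$ the system

$$
\begin{cases}
\partial_t\rho+\operatorname{div}(\rho u)=0,\\
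\rho(\partial_tu+u\cdot\nabla u)+\nabla P(\rho)=Lu+\operatorname{curl}B\times B,\\
\partial_tB+u\cdot\nabla B+B\operatorname{div}u=B\cdot\nabla u,\qquad \operatorname{div}B=0 .
\end{cases}\tag{1.1}
$$

Here $L=\mu\Delta+(\lambda+\mu)\nabla\operatorname{div}$ with $\mu>0$ and $\lambda+2\mu>0$. The pressure $P$ is smooth on $(0,\infty)$ with $P'>0$. We write
$$U=(a,u,b)=(\rho-1,\;u,\;B-e_3),\qquad x=(x_h,x_3),$$
and denote by $X(t)$ the flow map of $u$. Initial data always satisfy $\operatorname{div}b_0=0$ and $\inf\rho_0>0$.

### Previous results

In $\mathbb R^2$, Hu [9] obtained global solutions when the initial density and field arise from the constant state by a small deformation. He remarked, without proof, that this extends to three dimensions. Wu and Wu [16] treated data in $\mathbb R^2$ that are small in $L^1$- and $L^2$-based Sobolev spaces. Zhu [20] recently proved that in $\mathbb R^2$ smallness in $H^3$ alone gives a global solution that stays small in $H^3$.

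In three dimensions, small global solutions are known in the following settings:

- in a layer (Tan–Wang [15]);
- on the torus with a Diophantine background field (Wu–Zhai [17]);
- on the torus with background $e_3$ and a reflection symmetry (Li–Li–Wu–Xu [11]);
- in $\mathbb R^3$ with partial magnetic diffusion [6, 18].

For the incompressible system in $\mathbb R^3$, see Xu–Zhang [19], who impose an admissibility condition on the field, and Abidi–Zhang [1] and Deng–Zhang [2], who do not.

The compressible small-data problem in $\mathbb R^3$ is described as open in [4, 18]. An earlier preprint [7], whose proof I could not consult, announces global $H^2$ solutions. Growth of the current is known near Couette flow [3], where it is driven by the background shear.

### Results

Let $\mathbb S_n=\mathbb R^2\times(n,n+1)$ and
$$\|f\|_{\ell^pH^s}=\Big(\sum_{n\in\mathbb Z}\|f\|_{H^s(\mathbb S_n)}^p\Big)^{1/p}.$$
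Thus $\ell^2H^s=H^s$. The $\ell^1H^3$ norm is controlled by $\|f\|_{W^{5,1}}$, and also by $\|\langle x_3\rangle^\gamma f\|_{H^3}$ for any $\gamma>1/2$.

Suppose $b_0$ is small and compactly supported. The field line coming from $x_3=-\infty$ at horizontal position $y$ then leaves towards $x_3=+\infty$ at some position $\mathcal M(y)$. We call $\mathcal M$ the *field-line map*. A twisted flux tube $b_0=h(|x_h|,x_3)(-x_2,x_1,0)$, with $h\ge0$ a small nonzero bump, has $\mathcal M\ne\mathrm{id}$.

**Theorem 1 (global stability).** *There are $\varepsilon_0,C>0$ such that the following holds if $\varepsilon:=\|U_0\|_{\ell^1H^3}\le\varepsilon_0$.*

*(i) System (1.1) has a unique global solution $U\in C([0,\infty);H^3)$ with $u\in L^2_{\rm loc}([0,\infty);H^4)$. For all $t\geq0$,*
$$(1+t)^{\frac14}\|U\|_{H^2}+(1+t)^{\frac12}\|U\|_{L^\infty}+(1+t)^{\frac34}\|\partial_3U\|_{H^1}+\|X-\mathrm{id}\|_{W^{1,\infty}}\le C\varepsilon .$$

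*(ii) If moreover $U_0$ is compactly supported and $\mathcal M\neq\mathrm{id}$, then*
$$\inf_{t\ge0}\,(1+t)^{1/4}\|b(t)\|_{L^2}>0,\qquad \int_0^\infty\|\nabla u\|_{L^\infty}\,dt=\infty .$$

Part (ii) shows that the rate $t^{-1/4}$ is optimal. It also shows that the bound $\nabla u\in L^1_tL^\infty_x$, on which the approach of [9] rests, is false for general data.

**Theorem 2 (instability).** *Let $1<p\le2$, $s\in\mathbb N$, $0<\sigma\le1$ and $\varepsilon,M>0$. There are data $U_0\in C_c^\infty$ with $\|U_0\|_{\ell^pH^s}\le\varepsilon$, and a time $T$, such that the solution is smooth on $[0,T]$ and*
$$\|\nabla X(T)\|_{L^\infty}\ge M,\qquad \|\operatorname{curl}B(T)\|_{\ell^pL^2}\ge M .$$
*If $p=2$, then also $\|a(T)\|_{H^\sigma}\ge M$ and $\|b(T)\|_{H^\sigma}\ge M$.*

Thus $p=1$ is the exact threshold for bounded deformation, and the stability theorem of [20] is false in three dimensions. The instability is nonlinear: the linearized flow is uniformly bounded on every $H^s$.

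**Theorem 3 (generic growth).** *Let $s\ge4$ be an integer. For a residual set of data in $H^s$, either the solution breaks down in finite time, or*
$$\sup_{t\geq 0}\|\operatorname{curl}B(t)\|_{L^2}=\infty\quad\text{and}\quad \sup_{t\geq 0}\|b(t)\|_{H^\sigma}=\infty\ \text{ for every }\sigma>0 .$$

This is in the spirit of Parker's prediction [13] that relaxing, perfectly conducting fields generically form small scales. We do not decide which of the two alternatives occurs.

### Method

Theorem 1 is a critical problem: $\|\nabla u\|_{L^\infty}$ has size $\varepsilon/t$, so no loss in the decay rate is allowed. We obtain the exact rate by testing the momentum equation against the displacement of the fluid. The displacement gradient may grow like $t^{1/4}$ in $L^2$. By the frozen-in law, the $x_3$-derivative of the displacement decays like $t^{-1/4}$, up to a term that is summable in $x_3$. The two rates balance and keep the deformation bounded.

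For Theorem 2 we use a long flux tube with alternating twist. As it untwists, it stirs a pressure-balanced perturbation of the density and the field strength.

Several ingredients come from earlier work. The use of the inverse flow map follows [9]. Differentiation along the field and the displacement multiplier are familiar from Lagrangian treatments [1, 15, 19]. The cross term in Lemma 2.1 is of Kawashima type [10]. Deducing decay from distance, energy and dissipation is in the spirit of [12]. The scaling in Section 5 is that of reduced MHD [14]. For Baire arguments that turn instability into generic growth, see [5, 8].

## 2. Preliminaries

Put $D_t=\partial_t+u\cdot\nabla$, $c^2=P'(1)$, and
$$q=\rho^{-1}-1,\qquad W=\rho^{-1}B-e_3,\qquad \Pi=c^2a+b_3,$$
$$S=b\otimes b-\big(\tfrac12|b|^2+P(1+a)-P(1)-c^2a\big)I .$$
Then (1.1) reads

$$
\begin{cases}
D_ta+\operatorname{div}u=-a\operatorname{div}u,\\
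D_tb+e_3\operatorname{div}u-\partial_3u=b\cdot\nabla u-b\operatorname{div}u,\\
\rho D_tu=F:=Lu+\partial_3b-\nabla\Pi+\operatorname{div}S .
\end{cases}\tag{2.1}
$$

We use two standard facts from the local theory of hyperbolic–parabolic systems [10].

**(L)** Data in $H^s$, with $s\ge3$ an integer, generate a unique maximal solution $U\in C([0,T^*);H^s)$ with $u\in L^2_{\rm loc}([0,T^*);H^{s+1})$. If $T^*<\infty$, then $\|U\|_{H^3}+\|1/\rho\|_{L^\infty}$ is unbounded.

**(S)** Let $\bar U_j$ be bounded in $C([0,T];H^4)$, with velocities bounded in $L^2(0,T;H^5)$ and uniformly positive densities. Suppose they solve (2.1) up to errors tending to zero in $L^2(0,T;H^3)$. If $U_j(0)-\bar U_j(0)\to0$ in $H^3$, then for large $j$ the solution $U_j$ exists on $[0,T]$, and $U_j-\bar U_j\to0$ in $C([0,T];H^3)$. This is the usual energy estimate for a difference.

### A slice norm

Write $\|\cdot\|_k$ and $\langle\cdot,\cdot\rangle_k$ for the norm and inner product of $H^k(\mathbb R^3)$. Write $|\cdot|_{1/2}$ for the $\dot H^{1/2}(\mathbb R^2)$ norm on a horizontal plane, and set
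$$[f]=\sup_{x_3}\big(|f|_{1/2}+|\nabla f|_{1/2}\big),$$
where $\nabla$ is the full gradient.

On $\mathbb R^2$ we have $\dot H^{1/2}\cap\dot H^{3/2}\subset L^\infty$ and $\dot H^{1/2}\subset L^4$. Also $\partial_3|f|_{1/2}^2=2\int|\nabla_h|f\,\partial_3f\,dx_h$. Hence
$$\|f\|_{L^\infty}+\|\nabla f\|_{L^\infty_{x_3}L^4_{x_h}}\lesssim[f],\qquad [f]^2\lesssim\|\nabla f\|_1\|\partial_3f\|_1.\tag{2.2}$$
Since $H^1\subset L^2_{x_3}L^4_{x_h}$, it follows that
$$\|g\nabla f\|_0\lesssim[f]\|g\|_1,\qquad \|fg\|_k\lesssim[f]\|g\|_k\quad(k=0,1),\tag{2.3}$$
$$|\langle u\cdot\nabla g,g\rangle_m|\lesssim[\nabla u]\,\|g\|_m^2\quad(m=1,2).\tag{2.4}$$
We also use $\|fg\|_2\lesssim\|f\|_{L^\infty}\|g\|_2+\|g\|_{L^\infty}\|f\|_2$.

For a solution $U$, define
$$E=\|U\|_2,\qquad K=\big(E\,\|\partial_3U\|_1\big)^{1/2},\qquad \Gamma=[\nabla u].$$
In Sections 2–4, $E$ is small, and hence so is $K$. If $H$ is smooth and $H(0)=0$, then (2.2) gives $\|H(U)\|_2\lesssim E$ and $[H(U)]\lesssim K$. This applies to $U$, $q$ and $W$.

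### The linear estimate

**Lemma 2.1.** *Let $m\in\{1,2\}$, and let $\rho,u$ come from a solution with $E$ small. Suppose $V=(a',u',b')$ satisfies, with $\Pi'=c^2a'+b_3'$,*

$$
\begin{cases}
D_ta'+\operatorname{div}u'=G_0+\operatorname{div}h,\\
D_tb'+e_3\operatorname{div}u'-\partial_3u'=G_1+e_3\operatorname{div}h,\qquad \operatorname{div}b'=\operatorname{div}k,\\
\rho D_tu'=F':=Lu'+\partial_3b'-\nabla\Pi'+\operatorname{div}S' .
\end{cases}\tag{2.5}
$$

*Set $G=(G_0,G_1)$, $E'=\|V\|_m$, and*
$$D'=\|\nabla u'\|_m+\|\nabla\Pi'\|_{m-1}+\|\partial_3V\|_{m-1},\qquad R'=\|S'\|_m+\|h\|_{m+1}+\|\partial_3k\|_{m-1}.$$
*Then there are a functional $\mathcal E\simeq E'^2$ and a constant $c_0>0$ such that*
$$\frac{d}{dt}\mathcal E+c_0D'^2\lesssim(\Gamma+K^2)E'^2+\|G\|_mE'+R'^2 .$$

*Proof.* Let $\mathcal E^0=c^2\|a'\|_m^2+\|u'\|_m^2+\|b'\|_m^2$, and write $D_tu'=F'+qF'$. In $\frac d{dt}\mathcal E^0$ the first-order linear terms cancel. We have $|\langle\operatorname{div}h,\Pi'\rangle_m|\lesssim\|h\|_{m+1}\|\nabla\Pi'\|_{m-1}$ and, by (2.3),
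$$|\langle qF',u'\rangle_m|\lesssim\|qF'\|_{m-1}\|u'\|_{m+1}\lesssim K(D'+R')(E'+D').$$
With (2.4), this gives
$$\frac d{dt}\mathcal E^0+c_0\|\nabla u'\|_m^2\lesssim\Gamma E'^2+\|G\|_mE'+R'D'+K(D'+R')(E'+D').\tag{2.6}$$

Let $\Phi=\partial_3b'-\nabla\Pi'$. The identity $\Delta\Pi'=\operatorname{div}(\partial_3k-\Phi)$ controls $\nabla\Pi'$, then $\partial_3b'$, and then $\partial_3a'$. Thus
$$D'\lesssim\|\Phi\|_{m-1}+\|\nabla u'\|_m+R'.\tag{2.7}$$
From (2.5) and (2.3),
$$\|\partial_tu'-\Phi\|_{m-1}\lesssim\|\nabla u'\|_m+R'+KD',$$
$$\|\partial_t(a',b')\|_{m-1}\lesssim\|\nabla u'\|_m+KE'+\|G\|_m+R'.$$
An integration by parts gives $|\langle u',\partial_t\Phi\rangle_{m-1}|\lesssim\|\nabla u'\|_{m-1}\|\partial_t(a',b')\|_{m-1}$. Therefore
$$-\frac d{dt}\langle u',\Phi\rangle_{m-1}+\frac12\|\Phi\|_{m-1}^2\lesssim\|\nabla u'\|_m^2+R'^2+K^2(E'^2+D'^2)+\|G\|_mE'.$$
Take $\mathcal E=\mathcal E^0-\iota\langle u',\Phi\rangle_{m-1}$ with $\iota>0$ small and fixed. The claim follows from (2.6), (2.7), Young's inequality and the smallness of $K$. ∎

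## 3. Proof of Theorem 1(i)

### Step 1. Two energy inequalities

Let $D=\|\nabla u\|_2+\|\nabla\Pi\|_1+\|\partial_3U\|_1$. Apply Lemma 2.1 to (2.1) with $m=2$ and $h=k=0$. Here $\|G\|_2\lesssim KD+\Gamma E$ and $\|S\|_2\lesssim KE$. We obtain $\mathcal E_0\simeq E^2$ with
$$\frac d{dt}\mathcal E_0+c_0D^2\lesssim(\Gamma+K^2)E^2.\tag{3.1}$$
Note also that $\|F\|_1\lesssim D+KE$.

Since $D_t(B/\rho)=(B/\rho)\cdot\nabla u$, the operator
$$\partial_B=\rho^{-1}B\cdot\nabla=\partial_3+W\cdot\nabla$$
commutes with $D_t$. Let $V=(a',u',b')=\partial_BU$, and let $E_1,D_1$ be the quantities $E',D'$ for $m=1$. By (2.3), $\|V-\partial_3U\|_1\lesssim KE$. Also $\|W\cdot\nabla u\|_2\lesssim KD+\Gamma E$. Hence, using (2.2),
$$K^2\lesssim E(E_1+KE),\qquad \Gamma^2\lesssim D(D_1+KD+\Gamma E).$$
We conclude that
$$E_1\lesssim D+KE,\qquad K^2\lesssim EE_1+E^4,\qquad \Gamma^2\lesssim DD_1+(K+E^2)D^2.\tag{3.2}$$

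We now check that $V$ solves a system of the form (2.5). Since $\operatorname{div}W=-a'/\rho$,
$$\partial_B\operatorname{div}u=\operatorname{div}(u'-h)+\rho^{-1}a'\operatorname{div}u,\qquad h:=W\cdot\nabla u-W\operatorname{div}u .$$
Apply $\partial_B$ to $D_ta=-\rho\operatorname{div}u$ and to $D_tb=\rho u'-B\operatorname{div}u$. This gives the first two lines of (2.5), with $k=W\cdot\nabla b$ and
$$G_0=-a\operatorname{div}(u'-h)-2a'\operatorname{div}u,$$
$$G_1=b\cdot\nabla u'-b\operatorname{div}(u'-h)+a'\partial_Bu-(b'+\rho^{-1}a'B)\operatorname{div}u .$$

Since $\operatorname{div}B=0$, we have $\rho D_tu'=B\cdot\nabla(F/\rho)=\partial_3F+\partial_j(W_jF)$. This is the last line of (2.5), with
$$\operatorname{div}S'=-L(W\cdot\nabla u)-\partial_3(W\cdot\nabla b)+\nabla(W\cdot\nabla\Pi)+\operatorname{div}\partial_3S+\partial_j(W_jF).$$
In the second term we write $W\cdot\nabla b=\partial_j(W_jb)+\rho^{-1}a'b$. The entries of $S'$ can then be taken to be linear combinations of those of
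$$\nabla(W\cdot\nabla u),\quad\partial_3(W\otimes b),\quad\rho^{-1}a'b,\quad W\cdot\nabla\Pi,\quad\partial_3S,\quad W\otimes F .$$

The product estimates give $\|\partial_3k\|_0\lesssim[b]\|\partial_3W\|_1+[W]\|\partial_3b\|_1\lesssim KD$, and
$$R'\lesssim R:=\Gamma E+KD+K^2E,\qquad \|G\|_1\lesssim K(D_1+R)+\Gamma E_1 .$$
Lemma 2.1 therefore yields $\mathcal E_1\simeq E_1^2$ with
$$\frac d{dt}\mathcal E_1+c_0D_1^2\lesssim(\Gamma+K^2)E_1^2+R^2.\tag{3.3}$$

### Step 2. The bootstrap

Let $\alpha(t)=X(t)^{-1}$, and let $\zeta=x-\alpha$ be the displacement. Then $D_t\zeta=u$ and $\zeta(0)=0$, so $\zeta\in C([0,T^*);H^4)$.

Write $\tau=1+t$. Inside a time integral, $\tau$ is one plus the variable of integration. For $T<T^*$ set
$$\delta^2=\varepsilon^2+\sup_{t\le T}\tau^{-1/2}\Big(\tau E^2+\tau^2E_1^2+\int_0^t(\tau D^2+\tau^2D_1^2)\Big),\qquad Z=\sup_{t\le T}\big([\zeta]+[\nabla\zeta]\big).$$
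Both quantities are continuous in $T$, and $\delta+Z\lesssim\varepsilon$ at $T=0$. We assume $\delta+Z\le\delta_0$, with $\delta_0$ a small constant, and prove that $\delta+Z\lesssim\varepsilon$.

By (3.2),
$$E\le\delta\tau^{-1/4},\quad E_1\le\delta\tau^{-3/4},\quad K\lesssim\delta\tau^{-1/2},\quad\int_0^t\tau^{3/2}\Gamma^2\lesssim\delta^2\tau^{1/2}.\tag{3.4}$$
On a dyadic interval $2^j\le\tau\le2^{j+1}$, Cauchy–Schwarz gives $\int D\lesssim\delta2^{j/4}$ and $\int\Gamma\lesssim\delta$. Summing over $j$,
$$\int_0^t\tau^\nu D\lesssim\delta\tau^{\nu+1/4}\quad(\nu>-\tfrac14),\qquad\int_0^t\tau^\nu\Gamma\lesssim\delta\tau^{\max(\nu,0)}\quad(\nu\ne0).\tag{3.5}$$
Likewise $\int_{t'}^t\Gamma\lesssim\delta\big(1+\log\frac{1+t}{1+t'}\big)$.

Put $\eta^2=\varepsilon^2+\delta^3$, so that $\eta\lesssim\delta$. Integrating (3.1) gives
$$E^2+\int_0^tD^2\lesssim\eta^2.\tag{3.6}$$

Next multiply (3.1) by $\tau$ and (3.3) by $\tau^2$, and integrate. By (3.4) and (3.5), the right-hand sides contribute $O(\delta^3\tau^{1/2})$. Differentiating the weights produces $\int E^2$ and $\int\tau E_1^2$. By (3.2), the latter is $\lesssim\int\tau D^2+\delta^4\tau^{1/2}$, which is controlled by the first of the two weighted inequalities. Hence
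$$\delta^2\lesssim\eta^2+\sup_{t\le T}\tau^{-1/2}\int_0^tE^2.\tag{3.7}$$
It remains to estimate $Z$ and $\int_0^tE^2$.

### Step 3. The deformation stays small

The quantities $\partial_B\alpha$ and $\rho^{-1}\det\nabla\alpha$ are transported by the flow. With $q_0,W_0$ the initial values of $q,W$, this says
$$\partial_3\zeta=b-ae_3-\rho\,W_0\circ\alpha-b\cdot\nabla\zeta,\qquad\operatorname{div}\zeta=-a-\rho\,q_0\circ\alpha+Q.\tag{3.8}$$
Here $Q=\det(I-\nabla\zeta)-1+\operatorname{div}\zeta$ is a combination of minors of $\nabla\zeta$ of orders two and three. So $Q=\operatorname{div}J$ with $|J|\lesssim|\zeta||\nabla\zeta|$.

Let $f_0=(q_0,W_0)$ and $f=f_0\circ\alpha$. We claim that
$$\|f\|_{\ell^1H^2}+\sum_{|\gamma|\le2}\int_{\mathbb R}|\partial^\gamma f|_{1/2}\,dx_3\lesssim\varepsilon.\tag{3.9}$$

We have $\|f_0\|_{\ell^1H^3}\lesssim\varepsilon$. Since $\|\zeta\|_{W^{1,\infty}}\lesssim Z$ is small, composition with $\alpha$ is bounded on $\ell^1H^1$. Since $\nabla^2\alpha\in L^\infty_{x_3}L^4_{x_h}$, multiplication by $\nabla\alpha$ is bounded on $H^1(\mathbb S_n)$, uniformly in $n$. So composition is also bounded on $\ell^1H^2$. This proves (3.9) except for the terms with $|\gamma|=2$.

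For those terms, write
$$\nabla^2f=(\nabla^2f_0\circ\alpha)(\nabla\alpha,\nabla\alpha)-(\nabla f_0\circ\alpha)\nabla^2\zeta .$$
The first term is $O(\varepsilon)$ in $\ell^1H^1$. In the second, $\nabla f_0\circ\alpha$ is $O(\varepsilon)$ in $\ell^1H^2$. The product law $|g_1g_2|_{1/2}\lesssim\|g_1\|_{H^2(\mathbb R^2)}|g_2|_{1/2}$ completes the proof of (3.9).

Let $Y=\|\nabla\zeta\|_2$. By (2.3),
$$\|\partial^\gamma(u\cdot\nabla\zeta)-u\cdot\nabla\partial^\gamma\zeta\|_0\lesssim\Gamma Y+ZD\qquad(1\le|\gamma|\le3).\tag{3.10}$$
Thus $\frac d{dt}Y\lesssim D+\Gamma Y$. For $\delta_0$ small, Gronwall's lemma and (3.5) give
$$Y(t)\lesssim\int_0^t\Big(\frac{1+t}{1+t'}\Big)^{1/8}D(t')\,dt'\lesssim\delta\tau^{1/4}.\tag{3.11}$$

By (3.8), $\partial_3\zeta=g-W_0\circ\alpha$, where $\|g\|_2\lesssim E+KY\lesssim\delta\tau^{-1/4}$. For $|\gamma|\le2$, integrate $\partial_3|\partial^\gamma\zeta|_{1/2}^2$ in $x_3$ and use (3.9):
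$$\sup_{x_3}|\partial^\gamma\zeta|_{1/2}^2\lesssim Y\|g\|_2+Z\varepsilon\lesssim\delta^2+Z\varepsilon .$$
Therefore
$$Z\lesssim\delta.\tag{3.12}$$

### Step 4. The kinetic energy

We prove that
$$\int_0^t\|u\|_2^2\lesssim\eta^2\tau^{1/2},\qquad\|\zeta(t)\|_0\lesssim\eta\tau^{3/4}.\tag{3.13}$$
The conserved variables $U^c=(a,\rho u,b)$ satisfy $\partial_ta+\operatorname{div}(\rho u)=0$ and
$$\partial_t(\rho u)-L(\rho u)-\partial_3b+\nabla\Pi=\operatorname{div}(S-\rho u\otimes u)-L(au),$$
$$\partial_tb+e_3\operatorname{div}(\rho u)-\partial_3(\rho u)=\partial_j(b_ju-u_jb)+e_3\operatorname{div}(au)-\partial_3(au).$$
For $|\xi|\le1$, the Fourier transforms of the right-hand sides are bounded by $|\xi|$ times a function of $L^2$ norm $\lesssim KE$.

Fix $t$, and let $\omega(\xi)=\mathbf 1_{|\xi|\le1}\big(|\xi|^2+(1+t)^{-1}\big)^{-1/2}$. The energy estimate with this weight gives
$$\sup_{[0,t]}\|\omega\widehat{U^c}\|_{L^2}^2+\int_0^t\big\||\xi|\omega\,\widehat{\rho u}\big\|_{L^2}^2\lesssim\|\omega\widehat{U^c_0}\|_{L^2}^2+\Big(\int_0^tKE\Big)^2\lesssim(\varepsilon^2+\delta^4)\tau^{1/2}.$$
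For the initial term we used $\sup_{\xi_3}\|\widehat{U_0^c}(\cdot,\xi_3)\|_{L^2(\mathbb R^2)}\lesssim\varepsilon$ and $\int(\xi_3^2+\tau^{-1})^{-1}d\xi_3=\pi\tau^{1/2}$.

Since $\mathbf 1_{|\xi|\le1}=(|\xi|^2+(1+t)^{-1})\omega^2$, the same bound holds for $\int_0^t\|\mathbf 1_{|\xi|\le1}\widehat{\rho u}\|_{L^2}^2$. Moreover $\int_0^t\|au\|_0^2\lesssim\delta^4$, and (3.6) controls the frequencies $|\xi|\ge1$ of $u$. This proves the first bound in (3.13). The second follows from $\frac d{dt}\|\sqrt\rho\,\zeta\|_0\le\|\sqrt\rho\,u\|_0$.

### Step 5. The potential energy

Let $\mathfrak a(g_1,g_2)=-\langle Lg_1,g_2\rangle_2$, so that $\mathfrak a(\zeta,\zeta)\gtrsim Y^2$. Define
$$\mathcal I=\langle u,\zeta\rangle_2+\tfrac12\mathfrak a(\zeta,\zeta).$$
Use $\partial_tu=F+qF-u\cdot\nabla u$, $\partial_t\zeta=u-u\cdot\nabla\zeta$ and (3.8). With all brackets taken in $H^2$, we find

$$
\begin{aligned}
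\frac{d\mathcal I}{dt}+c^2\|a\|_2^2+\|b\|_2^2={}&\|u\|_2^2+\langle b,W_0\circ\alpha\rangle-\langle\Pi,q_0\circ\alpha\rangle\\
&+\langle b,\,a\,W_0\circ\alpha+b\cdot\nabla\zeta\rangle-\langle\Pi,\,a\,q_0\circ\alpha\rangle-\langle S,\nabla\zeta\rangle-\langle u,u\cdot\nabla\zeta\rangle\\
&+\langle\Pi,Q\rangle-\mathfrak a(u\cdot\nabla\zeta,\zeta)+\langle qF-u\cdot\nabla u,\zeta\rangle .
\end{aligned}\tag{3.14}
$$

*First line.* We claim that $|\langle U,f\rangle_2|\lesssim\varepsilon(K+D)$, componentwise. Consider $\int\partial^\gamma U\,\partial^\gamma f$ and use (3.9).

- If $|\gamma|\le1$, use $\sup_{x_3}\|\partial^\gamma U\|_{L^2(\mathbb R^2)}\lesssim K$.
- If $|\gamma|=2$ and $\partial^\gamma$ contains a horizontal derivative, the integral is at most $[U]\int|\partial^\gamma f|_{1/2}\,dx_3$.
- If $\partial^\gamma=\partial_3^2$, it is at most $D\|f\|_2$.

So the two brackets in the first line have time integral $\lesssim\varepsilon\delta\tau^{1/2}$.

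*Second line.* These terms are $\lesssim E(\varepsilon E+KY+ZE)\lesssim\delta^3\tau^{-1/2}$.

*Third line.* Using $Q=\operatorname{div}J$ for the $L^2$ part, we get $|\langle\Pi,Q\rangle|\lesssim DZY$. By (3.10), $|\mathfrak a(u\cdot\nabla\zeta,\zeta)|\lesssim(\Gamma Y+ZD)Y$. The last term is
$$\lesssim\|qF-u\cdot\nabla u\|_1\|\zeta\|_3\lesssim K(D+KE)\,\delta\tau^{3/4}.$$
By (3.4), (3.5), (3.11) and (3.12), each of these has time integral $\lesssim\delta^3\tau^{1/2}$.

Finally, $\mathcal I(0)=0$. The coercivity of $\mathfrak a$, (3.6) and (3.13) give
$$-\mathcal I(t)\lesssim E\|\zeta\|_0+E^2\lesssim\eta\delta\tau^{1/2}.$$
Integrating (3.14) and using (3.13), we obtain
$$\int_0^tE^2\lesssim\eta\delta\tau^{1/2}.$$

### Step 6. Conclusion

Now (3.7) gives $\delta^2\lesssim\eta\delta$, that is, $\delta^2\lesssim\varepsilon^2+\delta^3$. With (3.12), this yields $\delta+Z\lesssim\varepsilon$. If $\varepsilon_0$ is small, this bound holds for all $T<T^*$ by continuity.

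Since $E$ is small, the usual $H^3$ energy estimate for (2.1) gives
$$\frac d{dt}\big(c^2\|a\|_3^2+\|u\|_3^2+\|b\|_3^2\big)\lesssim(1+D)\|U\|_3^2 .$$
Indeed, the transport terms are $\lesssim D\|U\|_3^2$, while
$$\|U\nabla u\|_3\lesssim E\|\nabla u\|_3+D\|U\|_3,\qquad\|S\|_3\lesssim\|U\|_3,\qquad|\langle qF,u\rangle_3|\lesssim E(\|\nabla u\|_3+\|U\|_3)^2 .$$
Hence $T^*=\infty$ by (L). The stated bounds follow from (3.4), (3.12) and $\|\partial_3U\|_1\lesssim E_1+KE$. ∎

## 4. Proof of Theorem 1(ii)

Let $U_0$ be supported in $\mathbb D\times(-R_0,R_0)$, with $\mathbb D$ an open disc. For $R\ge R_0$, let $\gamma_y(l)$ be the integral curve of $B_0/\rho_0$ from $(y,-R)$ to $(\mathcal My,R)$. Its parameter interval has length $\lesssim R$. Since $\operatorname{div}B_0=0$, we have $dy\,dl=\rho_0\,dx$, and $\mathcal M$ is an area-preserving map of $\mathbb D$ onto itself.

The map $\mathcal M-\mathrm{id}$ vanishes near $\partial\mathbb D$, but not identically. It therefore has distance $d>0$ from the constants in $L^2(\mathbb D)$.

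By the frozen-in law, $X(t,\gamma_y(l))$ is an integral curve of $(B/\rho)(t)$. With $\Xi=X-\mathrm{id}$, this gives
$$\mathcal My-y+\Xi_h(t,\mathcal My,R)-\Xi_h(t,y,-R)=\int\frac{b_h}\rho\big(t,X(t,\gamma_y(l))\big)\,dl .$$
Apply Cauchy–Schwarz on the right and Poincaré's inequality on $\mathbb D$ on the left:
$$d\lesssim R^{1/2}\|b(t)\|_0+\sum_\pm\|\nabla\Xi(t,\cdot,\pm R)\|_{L^2(\mathbb D)}.\tag{4.1}$$

By (3.11), $\|\nabla\Xi(t)\|_0\lesssim\tau^{1/4}$. So for any $N\ge R_0$ there is $R\in[N\tau^{1/2},2N\tau^{1/2}]$ for which the sum in (4.1) is $\lesssim N^{-1/2}$. Fixing $N$ large gives $\|b(t)\|_0\gtrsim\tau^{-1/4}$.

Suppose now that $\nabla u\in L^1(0,\infty;L^\infty)$. Then $\nabla\Xi(t)$ converges in $C_0(\mathbb R^3)$ as $t\to\infty$. Hence the sum in (4.1) tends to zero as $R\to\infty$, uniformly in $t$. Fixing $R$ large and letting $t\to\infty$ contradicts $d>0$. ∎

## 5. Proof of Theorem 2

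We choose, in this order, a small $\varepsilon'\in(0,1)$, a large $A\ge1$, and a small $\kappa>0$. Set
$$z=\kappa x_3,\qquad\bar t=\kappa^2t,\qquad T=\kappa^{-2},\qquad\Lambda=(\varepsilon'/A)^p\kappa^{1-p}.$$
Then $\Lambda\to\infty$ as $\kappa\to0$, and
$$\kappa\Lambda\le1,\qquad A\kappa(\Lambda/\kappa)^{1/p}=\varepsilon'.\tag{5.1}$$

We work in the variables $y=(x_h,z)$. The symbol $\nabla=(\partial_1,\partial_2,\kappa\partial_z)$ still denotes the physical gradient. Let $(r,\vartheta)$ be polar coordinates for $x_h$, and let $x^\perp=(-x_2,x_1,0)$.

Implicit constants may depend on $A$ and $\varepsilon'$, but not on $\kappa$. The constants $c_1,C_1>0$ are independent of all three. We write $\mathcal O(m)$ for a function supported in $|z|\le2\Lambda$ whose $y$-derivatives of each order are $\lesssim m\langle x_h\rangle^{-2}$ for $0\le\bar t\le1$.

### Step 1. An untwisting flux tube

Take a nonzero radial $g\in C_c^\infty(\mathbb R^2)$ supported in the unit disc. Define the radial function $\psi(\bar t,x_h)$ by
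$$\widehat\psi(\bar t,\xi)=|\xi|^{20}e^{-\bar t/(\mu|\xi|^2)}\,\widehat g(\xi),\qquad\text{so that}\qquad\mu\Delta_h\partial_{\bar t}\psi=\psi .$$
Because of the factor $|\xi|^{20}$, all spatial derivatives of $\partial_{\bar t}^j\psi$ with $j\le2$ are $O(\langle x_h\rangle^{-6})$. Write $\nabla_h^\perp\psi=\Omega(\bar t,r)x^\perp$. Then $\Omega(0,r)=0$ for $r\ge1$.

The function $\partial_r\Omega(1,\cdot)$ does not vanish identically on $(1,\infty)$. Otherwise, by decay, $\psi(1)$ would have compact support. Then $\widehat\psi(1)$ would be a nonzero entire function vanishing to infinite order at $0$, which is impossible.

Fix $f\in C_c^\infty(1,\infty)$ with $f\,\partial_r\Omega(1,\cdot)\not\equiv0$. Fix $\chi\in C_c^\infty(-2,2)$ with $\chi=1$ on $[-1,1]$. Define
$$\varphi=A\,\Omega(\bar t,r)\chi(z/\Lambda)\sin z,\qquad\beta=\partial_z\varphi\,x^\perp,\qquad w=\partial_{\bar t}\varphi\,x^\perp,$$
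$$\theta=A\,\chi(z/\Lambda)f(r)\cos2(\vartheta-\varphi),\qquad\varpi=\int_r^\infty(\partial_z\varphi)^2r'\,dr'.$$
The fields $\beta$ and $w$ are horizontal and divergence free. Since $x^\perp\cdot\nabla=\partial_\vartheta$, direct computation gives

$$
\begin{gathered}
\partial_{\bar t}\beta=\partial_zw,\qquad w\cdot\nabla\beta=\beta\cdot\nabla w,\qquad\beta\cdot\nabla\beta=\nabla_h\varpi,\\
\mu\Delta_hw+\partial_z\beta=(\varphi+\partial_z^2\varphi)x^\perp=\mathcal O(\Lambda^{-1}),\\
(\partial_{\bar t}+w\cdot\nabla)\theta=0,\qquad(\partial_z+\beta\cdot\nabla)\theta=\mathcal O(\Lambda^{-1}).
\end{gathered}\tag{5.2}
$$

The approximate solution $U^*=(a^*,u^*,b^*)$ is defined by
$$u^*=\kappa^2w,\qquad b^*=\kappa(\beta+\theta e_3),\qquad P(1+a^*)-P(1)+b_3^*+\tfrac12|b^*|^2=\kappa^2\varpi .$$
Thus $a^*=-\kappa\theta/c^2+\mathcal O(\kappa^2)$, and this expansion can be differentiated in $\bar t$.

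Let $F^*$ be the expression $F$ of (2.1) evaluated at $U^*$. By (5.2) and $\kappa\le\Lambda^{-1}$,
$$F^*=Lu^*+\partial_3b^*+\operatorname{div}(b^*\otimes b^*)-\kappa^2\nabla\varpi=\mathcal O(\kappa^2/\Lambda).$$
With $D_t^*=\partial_t+u^*\cdot\nabla$, (5.2) also shows that
$$\mathcal R_a:=D_t^*a^*,\qquad\mathcal R_u:=D_t^*u^*,\qquad\mathcal R_b:=D^*_tb^*-\partial_3u^*-b^*\cdot\nabla u^*$$
are all $\mathcal O(\kappa^4)$.

### Step 2. The data

At $\bar t=0$, $\varphi$ vanishes on the support of $f$. So $\theta(0)=\chi(z/\Lambda)\operatorname{div}_h\Theta$, where $\Theta=\frac A2f(r)\sin(2\vartheta)\,x^\perp$. Take
$$a_0=-\kappa\theta(0)/c^2,\qquad u_0=0,\qquad b_0=b^*(0)-\kappa^2\Lambda^{-1}\chi'(z/\Lambda)\Theta .$$
These data lie in $C_c^\infty$ and satisfy $\operatorname{div}b_0=0$ and $U_0-U^*(0)=\mathcal O(\kappa^2)$. By (5.1), $\|U_0\|_{\ell^pH^s}\le C_1\varepsilon'$. We fix $\varepsilon'$ so that $C_1\varepsilon'\le\varepsilon$.

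Both $U_0$ and $U^*$ are invariant under rotation by $\pi$ about the $x_3$-axis. By uniqueness, so is the solution $U$.

### Step 3. The error

Let $\tilde U=U-U^*=(\tilde a,v,\tilde b)$. Tildes denote differences in general. In this step, $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $H^3(\mathbb R^3_y)$. Put
$$\mathsf E=\|\tilde U\|,\qquad\mathsf D=\|\nabla v\|+\kappa\mathsf E,\qquad\nu=(p-1)/8 .$$

**Claim.** For small $\kappa$, the solution exists on $[0,T]$ and
$$\sup_{[0,T]}\mathsf E^2+\int_0^T\mathsf D^2\lesssim\kappa^{2+6\nu}.\tag{5.3}$$

By continuity and (L), it suffices to prove (5.3) on any interval $[0,T']\subset[0,T]$ on which $\mathsf E\le\kappa^{1+\nu}$. On such an interval, multiplication by $U$ or $q$ has norm $\lesssim\kappa$ on $H^3_y$. Also $\|\tilde q\|\lesssim\mathsf E$ and $\|\tilde S\|\lesssim\kappa\mathsf E$.

The error satisfies

$$
\begin{aligned}
D_t\tilde a+\operatorname{div}v&=-v\cdot\nabla a^*-a\operatorname{div}v-\mathcal R_a,\\
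D_t\tilde b+e_3\operatorname{div}v-\partial_3v&=-v\cdot\nabla b^*+b\cdot\nabla v-b\operatorname{div}v+\tilde b\cdot\nabla u^*-\mathcal R_b,\\
D_tv-Lv-\partial_3\tilde b+\nabla\tilde\Pi&=-v\cdot\nabla u^*+\operatorname{div}\tilde S+q\operatorname{div}\Sigma+(1+q)F^*-\mathcal R_u .
\end{aligned}
$$

Here $(\operatorname{div}\Sigma)_i=\partial_j\Sigma_{ij}=(F-F^*)_i$, with
$$\Sigma_{ij}=\mu\partial_jv_i+\big((\lambda+\mu)\operatorname{div}v-\tilde\Pi\big)\delta_{ij}+\tilde b_i\delta_{j3}+\tilde S_{ij}.$$

We need two bounds on $v$. First, $\partial_z^jv_h$ is odd in $x_h$, so it has mean zero on circles and satisfies the planar Hardy inequality. Derivatives that include a horizontal direction are controlled directly by $\|\nabla v\|$. Hence
$$\sum_{|\gamma|\le3}\|\langle x_h\rangle^{-1}\partial_y^\gamma v_h\|_{L^2_y}\lesssim\mathsf D.\tag{5.4}$$
Second, with $n=2/\nu$, the planar Gagliardo–Nirenberg inequality gives
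$$\mathcal N:=\sum_{|\gamma|\le3}\|\partial_y^\gamma v\|_{L^2_zL^n_{x_h}}\lesssim\mathsf E^\nu\|\nabla v\|^{1-\nu}\lesssim\kappa^{-\nu}\mathsf D,\qquad\text{so}\qquad\mathcal N\mathsf E\lesssim\kappa\mathsf D.\tag{5.5}$$

Pair the error equations with $c^2\tilde a$, $\tilde b$ and $v$. The first-order linear terms cancel, and $L$ controls $\|\nabla v\|^2$. We estimate the other terms in four groups.

*(a) Transport.* The part $u^*\cdot\nabla$ contributes $\lesssim\kappa^2\mathsf E^2$. The part $v\cdot\nabla$ contributes $\|\operatorname{div}v\|_{L^\infty}\mathsf E^2$, plus commutators. These involve $\partial_y^\gamma v\cdot\nabla\partial_y^{\gamma'}\tilde U$ with $|\gamma|\ge1$ and $|\gamma|+|\gamma'|\le3$.

Each such product has $L^2$ norm $\lesssim\mathcal N\mathsf E$. To see this, let $1/n+1/n_*=1/2$. For $|\gamma|=1,2,3$ respectively, use Hölder's inequality in
$$L^\infty\times L^2,\qquad L^\infty_zL^n\times L^2_zL^{n_*},\qquad L^2_zL^n\times L_z^\infty L^{n_*}.$$
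By (5.5), the total contribution is $\lesssim\kappa\mathsf E\mathsf D$.

*(b) Products.* By (5.4),
$$\|v\cdot\nabla U^*\|\le\|v_h\cdot\nabla_hU^*\|+\kappa\|v_3\partial_zU^*\|\lesssim\kappa\mathsf D .$$
The terms $a\operatorname{div}v$, $b\cdot\nabla v$, $b\operatorname{div}v$ and $\tilde b\cdot\nabla u^*$ also have norm $\lesssim\kappa\mathsf D$. Finally $|\langle\operatorname{div}\tilde S,v\rangle|\lesssim\|\tilde S\|\|\nabla v\|$. The total is $\lesssim\kappa\mathsf E\mathsf D$.

*(c) The term $\langle q\,\partial_j\Sigma_{ij},v_i\rangle$.* We have $\|\Sigma\|\lesssim\mathsf E+\mathsf D$, and $\|\Sigma_{31}\|+\|\Sigma_{32}\|\lesssim\mathsf D$. Expand by the Leibniz rule, and integrate $\partial_j$ by parts when no derivative falls on $q$. The terms in which $\partial_j$ lands on $v$ are $\lesssim\kappa\|\Sigma\|\mathsf D$. All other terms have the form
$$\int\partial_y^{\gamma'}q\;\partial_y^{\gamma''}\Sigma_{ij}\;\partial_y^\gamma v_i\,dy,\qquad|\gamma|,|\gamma'|,|\gamma''|\le3,\quad|\gamma'|+|\gamma''|\le4,$$
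with an additional factor $\kappa$ when $j=3$.

Split $q=q^*+\tilde q$. By Sobolev embedding, $\partial_y^{\gamma'}\tilde q\,\partial_y^{\gamma''}\Sigma$ has norm $\lesssim\mathsf E\|\Sigma\|$ in $L^2_z(L^1\cap L^2)_{x_h}$. So $\tilde q$ contributes $\lesssim\mathsf E\|\Sigma\|\mathcal N\lesssim\kappa\|\Sigma\|\mathsf D$.

For $q^*=\mathcal O(\kappa)$ there are three cases.

- If $i\le2$, (5.4) gives the bound $\kappa\|\Sigma\|\mathsf D$.
- If $i=j=3$, the additional factor gives $\kappa^2\|\Sigma\|\mathsf E\le\kappa\|\Sigma\|\mathsf D$.
- If $i=3$ and $j\le2$, the bound is $\kappa\|\Sigma_{3j}\|\mathsf E\lesssim\kappa\mathsf D\mathsf E$.

The total is $\lesssim\kappa\mathsf D(\mathsf E+\mathsf D)$.

*(d) Residuals.* The derivatives of $(1+q^*)F^*$ have norm $\lesssim\kappa^2\Lambda^{-1/2}$ in the dual of $L^2_zL^n_{x_h}$. By (5.5), this term contributes $\lesssim\kappa^{2-\nu}\Lambda^{-1/2}\mathsf D$. The term $\tilde qF^*$ contributes $\lesssim\kappa^2\mathsf E^2$. The terms $\mathcal R$ contribute $\lesssim\kappa^4\Lambda^{1/2}\mathsf E\le\kappa^2\Lambda^{-1/2}\mathsf D$.

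Combining (a)–(d), for small $\kappa$ we obtain
$$\frac d{dt}\big(c^2\|\tilde a\|^2+\|v\|^2+\|\tilde b\|^2\big)+c_0\mathsf D^2\lesssim\kappa^2\mathsf E^2+\kappa^{4-2\nu}\Lambda^{-1}.$$
Also $\mathsf E(0)^2\lesssim\kappa^4\Lambda\le\kappa^2\Lambda^{-1}$. Since $T=\kappa^{-2}$ and $\Lambda^{-1}\lesssim\kappa^{8\nu}$, Gronwall's lemma proves (5.3).

### Step 4. Growth

Consider the horizontal planes with $|z|\le\Lambda$ and $|\sin z|\ge1/2$. They fill a set of $x_3$-measure at least $\Lambda/\kappa$. On each of them, at $\bar t=1$,
$$\theta=Af(r)\cos2\big(\vartheta-A\Omega(1,r)\sin z\big).$$
Integrating in $\vartheta$ shows that $\|\partial_r\theta\|_{L^2(\mathbb R^2)}\ge c_1A^2$. Also $\|\theta\|_{H^2(\mathbb R^2)}\le C_1A^3$. Interpolating $\dot H^1$ between $\dot H^\sigma$ and $\dot H^2$ gives
$$\|\theta\|_{\dot H^\sigma(\mathbb R^2)}\ge c_1A^{1+\sigma}.$$

By (5.3) and the trace theorem, $b_3=\kappa\theta+o(\kappa)$ and $a=-\kappa\theta/c^2+o(\kappa)$ in $H^1(\mathbb R^2)$. Likewise $\partial_3b_h=o(\kappa)$ in $L^2(\mathbb R^2)$. All these estimates are uniform in $z$.

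For $p\le2$, the $\ell^pL^2$ norm dominates the $L^p_{x_3}L^2_{x_h}$ norm. So (5.1) gives
$$\|\operatorname{curl}B(T)\|_{\ell^pL^2}\ge c_1\kappa A^2(\Lambda/\kappa)^{1/p}=c_1\varepsilon'A .$$
For $p=2$, the same computation gives $\|a(T)\|_{H^\sigma},\|b(T)\|_{H^\sigma}\ge c_1\varepsilon'A^\sigma$.

Finally, by (5.3) and (5.5),
$$\int_0^T\|v\|_{L^\infty}\lesssim\int_0^T\mathcal N\lesssim\kappa^{2\nu}.$$
In the variables $y$, the field $u^*$ has Lipschitz constant $\lesssim\kappa^2$. Hence, in these variables, the flows of $u$ and $u^*$ differ by $o(1)$ uniformly on $[0,T]$.

On the plane $z=\pi/2$, for $r>1$, the time-$T$ flow of $u^*$ is the rotation by the angle $A\Omega(1,r)$. This map does not depend on $\kappa$, and it stretches some pair of points by a factor at least $c_1A$. Thus $\|\nabla X(T)\|_{L^\infty}\ge c_1A/2$ for small $\kappa$.

Choosing $A$ large and then $\kappa$ small proves the theorem. ∎

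## 6. Proof of Theorem 3

The data form an open subset $\mathcal X$ of a closed subspace of $H^s$, so $\mathcal X$ is a Baire space. For $n\ge1$, let
$$\mathcal F_n=\{U_0\in\mathcal X:\ T^*=\infty,\ \sup_t\|b(t)\|_{H^{1/n}}\le n\},$$
$$\mathcal G_n=\{U_0\in\mathcal X:\ \|b(t)\|_{H^{1/n}}>n\ \text{ for some }t<T^*\}.$$
These sets are disjoint, and $\mathcal G_n$ is open by (S). We show that $\mathcal F_n\subset\overline{\mathcal G_n}$.

Let $U_0\in\mathcal F_n$, with solution $U$, and let $\varepsilon>0$ be small. By Theorem 2 there is a smooth solution $U^\sharp$ on some interval $[0,T]$ with
$$\|U^\sharp(0)\|_{H^s}\le\varepsilon,\qquad\|b^\sharp(T)\|_{H^{1/n}}\ge2n+1 .$$
Put $\bar U_j=U+U^\sharp(t,x-je_1)$. The errors that $\bar U_j$ leaves in (2.1) are interactions between the two summands. They tend to zero in $L^2(0,T;H^3)$ as $j\to\infty$, as one sees by approximating both summands by compactly supported functions.

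By (S), for large $j$ the solution with data $\bar U_j(0)$ exists on $[0,T]$ and is close to $\bar U_j$. So $\bar U_j(0)\in\mathcal G_n$, and it lies within $\varepsilon$ of $U_0$.

Thus $\mathcal F_n$ is contained in the boundary of an open set, and so it is nowhere dense. For data outside $\bigcup_n\mathcal F_n$, either $T^*<\infty$ or $b$ is unbounded in every $H^\sigma$ with $\sigma>0$. In the second case, the energy inequality bounds $\|b\|_{L^2}$. Hence $\|\operatorname{curl}B\|_{L^2}=\|\nabla b\|_{L^2}$ is unbounded. ∎
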